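\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ee}{\epsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Branching scaling limits in conformal aggregation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the aggregate Loewner evolution $\mathrm{ALE}(0,\eta)$, in which slits of capacity $c$ are attached to a growing cluster with density proportional to $|\Phi_n'(e^{\sigma+i\theta})|^{-\eta}$. For $1<\eta<2$ we show that the cluster begins to branch macroscopically when $\sigma$ is of order $c^{(\eta+1)/(2\eta-2)}$. Below this order it converges to a straight slit as $c\to0$. At this order every scaling limit is a random tree, whose tips follow hyperbolic geodesics, compete for harmonic measure, and split at the times of a Poisson process. For $\eta<\eta_*=1.5465\ldots$ we prove that the limit is unique and that every fork opens at the angle $2\pi/5$. This range contains $\eta=3/2$, where the speed of a tip is proportional to its harmonic measure, as in diffusion limited aggregation.
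\end{abstract}

\maketitle

\section{Introduction and main results}
\subsection{Introduction}
Loewner's equation encodes a growing compact set in the plane by recording where on the unit circle growth takes place. When the driving function is piecewise constant, the set is built by composing slit maps. Hastings and Levitov \cite{HL} and Carleson and Makarov \cite{CM1} used such compositions to model diffusion limited aggregation (DLA) and related processes. In these processes, microscopic particles guided by harmonic measure organise themselves into macroscopic random branches, and one would like to prove that this happens in a scaling limit.

The models without feedback are well understood. Rohde and Zinsmeister \cite{RZ} constructed the rescaled limit of $\mathrm{HL}(0)$. Johansson and Sola \cite{JS} did the same for L\'evy driving processes, and studied compound Poisson models in which a parameter localizes the growth near the latest slit. The branches of these hulls come from particles of macroscopic size. When the particles are small, $\mathrm{HL}(0)$ converges to a disk \cite{NT}.

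In the aggregate Loewner evolution $\mathrm{ALE}(0,\eta)$ of Sola, Turner and Viklund \cite{STV}, the cluster itself localizes the growth. Let $\Phi_n$ map the exterior disk onto the complement of the cluster $K_n$, with $\Phi_0(z)=z$. Then $\Phi_{n+1}$ is obtained by precomposing $\Phi_n$ with the map that has derivative $e^c$ at infinity and omits a radial slit at $e^{i\theta}$. The angle $\theta$ has conditional density proportional to
\begin{equation}\label{ale}
|\Phi_n'(e^{\sigma+i\theta})|^{-\eta},
\end{equation}
where $\sigma>0$ is a regularization parameter. Three kinds of limit as $c\to0$ have been found. One obtains a disk if $\eta\le1$ and $\sigma$ is not too small \cite{NST1,NST2}, a straight slit if $\eta>1$ and $\sigma$ is a sufficiently high power of $c$ \cite{STV}, and $\mathrm{SLE}(4)$ if $\eta<-2$ and $\sigma$ is very small \cite{Hig1}. Higgs \cite{Hig2} has also shown that, for $\eta>1$ and very small $\sigma$, slits present at the start grow according to the Laplacian path model of \cite{Sel,CM2}. No new branch is created in any of these limits.

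\subsection{Main results}
We show that $\mathrm{ALE}(0,\eta)$, started from the disk, has scaling limits that are random trees. To our knowledge these are the first small-particle limits in the Hastings--Levitov family in which the feedback creates macroscopic random branches. Let $1<\eta<2$ and suppose that
\begin{equation}\label{window}
\sigma c^{-\gamma}\to\nu\in[0,\infty),\qquad \gamma=\frac{\eta+1}{2(\eta-1)}.
\end{equation}
Our main result, Theorem \ref{main}, states that every limit of the clusters is a finite binary tree attached to the disk. Its tips move according to the Laplacian path model, and they split at the times of a Poisson process with intensity $C_\eta\nu^{\eta-1}$, where $0<C_\eta<\infty$. Hence the slit limit of \cite{STV} holds whenever $\sigma=o(c^\gamma)$, and this condition is sharp. The exponent $\gamma$ appears in \cite{STV} in connection with a simplified Markovian model. If in addition
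\begin{equation}\label{etastar}
\eta<\eta_*=25\left(11+\frac{24}{\sqrt5}\log\frac{1+\sqrt5}{2}\right)^{-1}=1.5465\ldots,
\end{equation}
then the clusters converge in law, and all forks of the limit have the angle $2\pi/5$. The speed of a tip is proportional to the power $2\eta-2$ of its harmonic measure, so \eqref{etastar} includes the growth rule of DLA, at $\eta=3/2$.

Section \ref{prel} collects estimates for the Loewner equation with several tips. In Section \ref{forks} we study the splitting of one tip into two. The symmetric fork with angle $2\pi/5$ is known, as is the linear stability analysis of such self-similar solutions; see \cite{Sel,Has,CM2}, and \cite{DPSR} for its appearance in river networks. A microscopic splitting is far from symmetric, so we need a global statement. We find a comparison principle for the two competing tips, and deduce in Proposition \ref{rigid} that for $\eta\le\eta_*$ there is no other fork. This leads to uniqueness of the limiting tree in Proposition \ref{unique}. In Section \ref{agg} we show that rare, slightly misplaced particles produce such forks, and we prove Theorem \ref{main}. Loewner trees with prescribed branching and no competition between the tips have been studied by Healey and Menon \cite{HM}.

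Our trees have finitely many branches. We do not treat $\nu=\infty$, and we make no claim about the dimension of DLA.

\section{Preliminaries}\label{prel}
\subsection{The Loewner equation with several tips}
Fix a time horizon $T$. We work in the upper half-plane $\HH$ with the $2\pi$-periodic maps $F_t(w)=\Phi_t(e^{-iw})$. Real points and their distances are taken modulo $2\pi$, and we write $Q(u)=2\sin(u/2)$. Given finitely many real points $x_j$, called \emph{tips}, and measurable \emph{rates} $\lambda_j(t)\ge0$ with sum $1$, we consider
\begin{equation}\label{loewner}
\partial_tF_t(w)=-F_t'(w)\sum_l\lambda_l\cot\frac{w-x_l}{2},\qquad
\dot x_j=\sum_{l\ne j}\lambda_l\cot\frac{x_j-x_l}{2},
\end{equation}
with $F_0(w)=e^{-iw}$. We also allow a tip to be displaced instantaneously, finitely many times, and call such a displacement a \emph{kick}.

The value $F_t(z)$ is constant along the characteristics $\dot z=\sum_l\lambda_l\cot((z-x_l)/2)$. When time runs backwards, $\im z$ increases. On the real line the characteristics form the \emph{boundary flow}. Put $H_j(w,t)=F_t'(w)/Q(w-x_j(t))$. Differentiation along a characteristic gives
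\begin{align}
\frac{d}{dt}\log F_t'(z)&=\sum_l\frac{2\lambda_l}{Q(z-x_l)^2},\label{dF}\\
\frac{d}{dt}\log H_j(z,t)&=\frac{\lambda_j}{2}+\sum_{l\neq j}\lambda_l\,G(z-x_j,x_j-x_l),\label{dH}
\end{align}
where
\[
G(u,d)=\frac{2}{Q(u+d)^2}+\frac{2\cos(u/2)}{Q(u+d)Q(d)}.
\]
When the limit exists we write
\[
\omega_j(t)=\lim_{y\downarrow0}H_j(x_j+iy,t),\qquad \beta_j=\frac1{|\omega_j|},\qquad \pi_j=\frac{\beta_j^\eta}{\sum_l\beta_l^\eta},
\]
and call $\beta_j$ the \emph{strength} of the tip. At the end of an analytic slit, $\omega_j=F_t''(x_j)$, and a disk of small radius $r$ about that end has harmonic measure proportional to $\sqrt{\beta_jr}$.

For $0<y'\le y\le1$ and $t\le T$ we have
\begin{equation}\label{koebe}
\left|\frac{F_t''}{F_t'}(x+iy)\right|\le\frac Cy,\qquad
\frac{y'}{|F_t'(x+iy')|}\le\frac{Cy}{|F_t'(x+iy)|}.
\end{equation}
Indeed, $F_t=e^{-i\psi}$ with $\psi$ univalent in $\HH$, and $|F_t|\asymp1$ in this strip. Koebe's distortion theorem (see \cite{Pom}) bounds $y\psi''/\psi'$ and shows that $y/|\psi'(x+iy)|$ is non-decreasing in $y$. By \eqref{dF}, $|F_t'(x+iy)|\asymp1$ when $\min(\sqrt t,1)\le y\le1$. Hence
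\begin{equation}\label{upper}
y/|F_t'(x+iy)|\le C(y+\sqrt t),\qquad \beta_j(t)\le C\sqrt t.
\end{equation}

We shall use the standard fact that if the measures $\sum_l\lambda_l\delta_{x_l}\,dt$ converge weakly, then the maps converge locally uniformly, and uniformly in $t\le T$ (see \cite{JST}). The proof, by Gr\"onwall's lemma for the backward characteristics, applies equally when rescaled versions of \eqref{loewner} converge to the chordal equation.

\subsection{The behavior of the maps near a tip}
The strength of a tip is a boundary quantity, but it can be read off in the interior.

\begin{lem}\label{straight}
Fix a tip $j$ and an interval $[t-h,t]$. Put $\tau(s)=\int_s^t\lambda_j$ and assume that $\tau=\tau(t-h)>0$. Let $d\le1$ be a lower bound for the distance from $x_j$ to the other tips, let $\xi_k$ be the kicks of $x_j$, at times $s_k$, and set
\[
e=\frac{\tau}{d^2}+\int_{t-h}^t\sum_{l\ne j}\frac{\lambda_l\,ds}{Q(x_j-x_l)^2}+\sum_k\frac{|\xi_k|}{\sqrt{\tau(s_k)}}.
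\]
If $e$ is small enough and $0<y\le\sqrt\tau$, the backward characteristic from $x_j(t)+iy$ arrives at a point $x_j(t-h)+u$ with
\begin{equation}\label{arrive}
\begin{gathered}
u^2=-(y^2+4\tau)(1+O(e)),\\
H_j(x_j+iy,t)=H_j(x_j+u,t-h)(1+O(e)).
\end{gathered}
\end{equation}
Consequently, for $0<y'<y$,
\begin{equation}\label{flat}
H_j(x_j+iy,t)/H_j(x_j+iy',t)=1+O(e+y^2/\tau).
\end{equation}
\end{lem}
\begin{proof}
Let $u=z-x_j$, $U=u^2$ and $Y(s)=y^2+4\tau(s)$. As long as $|U+Y|\le Y/2$ we have $|u|\le d/2$, and
\[
\dot U=4\lambda_j+O(|U|)\Big(\lambda_j+\sum_{l\ne j}\lambda_lQ(x_j-x_l)^{-2}\Big).
\]
A kick changes $U$ by $O(Y(s_k)|\xi_k|/\sqrt{\tau(s_k)})$. Since $Y$ increases as $s$ decreases, integration gives $|U+Y|\le CeY$. For small $e$ this holds throughout the interval. By \eqref{dH}, $\log H_j$ changes by $O(e)$ between the kicks, and a kick changes it by $O(|\xi_k|/|u|)$. This proves \eqref{arrive}, and \eqref{flat} follows from the first estimate in \eqref{koebe}.
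\end{proof}

We record three consequences. First, $\omega_j(t)$ exists if there are no kicks, the tips are distinct, and $\lambda_j$ is bounded below just before $t$. Second, \eqref{arrive} and \eqref{koebe} give
\begin{equation}\label{harnack}
\beta_j(t)\ge\beta_j(t-h)/C
\end{equation}
when $e$ is small; if $\tau=0$ this follows directly from \eqref{dH}. Third, \emph{$\omega_j$ passes to the limit} along a convergent sequence of evolutions, possibly rescaled, provided that $e\le Ch+o(1)$ and $\tau\ge h/C-o(1)$ for each small $h$. To see this, apply \eqref{flat} with $y=h$, pass to the limit at the interior point, and let $h\to0$.

\begin{lem}\label{apart}
Given $k$ and $d_0>0$ there is $d_1>0$ with the following property. If $k$ tips start at mutual distances at least $d_0$, and the kicks have total size at most $d_1$, then the distances remain at least $d_1$ up to time $T$.
\end{lem}
\begin{proof}
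We bound from below the lengths of arcs made of $i$ consecutive gaps, by downward induction on $i$. For $i=k$ the length is $2\pi$. Suppose that all arcs of $i+1$ gaps have length at least $\ell$, and that an arc of $i$ gaps has length $D\le\ell/2$. Tips in the closed arc push its endpoints apart, and all other tips are at distance at least $\ell/2$ from it. Hence $\dot D\ge-CD/\ell^2$ between kicks.
\end{proof}

\section{Forks and Laplacian trees}\label{forks}
\subsection{A comparison principle for two tips}
Near a tip the map looks like $f_0(w)=w^2/2$. We start two tips $x_1\le x_2$ from this map, at least one of them at the origin, and let them evolve by the chordal equation
\begin{equation}\label{chordal}
\partial_tf_t=-f_t'\sum_{j=1}^2\frac{2\lambda_j}{w-x_j},\qquad \dot x_1=-\frac{2\lambda_2}{d},\quad \dot x_2=\frac{2\lambda_1}{d},
\end{equation}
where $d=x_2-x_1$ and $\lambda_1+\lambda_2=1$. Then $d(t)^2=d(0)^2+4t$. The quantities $H_j$, $\omega_j$, $\beta_j$ and $\pi_j$ are defined as before, with $Q(u)$ replaced by $u$.

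Fix $t$ and follow the backward characteristic $z$ from $x_2(t)+iy$. We use the variables
\[
r=\log\frac{d(t)}{d(s)},\qquad u=\frac{2(z-x_2)}{d},\qquad p(r)=\lambda_1(s).
\]
A computation gives $du/dr=v_p(u)$ and $d\log H_2/dr=-p\,g(u)$, where
\[
v_p(u)=(1-p)\Big(u-\frac4u\Big)+p\,\frac{u(u+4)}{u+2},\qquad g(u)=\frac{2(u+4)}{(u+2)^2}.
\]
Note that $\im v_p(u)\ge\im u$ in $\HH$. For a constant $P\in[0,1]$ put $k_P=gv_0/v_P$. Then
\begin{equation}\label{kP}
\frac{2}{k_P(u)}=(1-P)\Big(u+\frac4{u+4}\Big)+P\,\frac{u^2}{u-2}.
\end{equation}

\begin{lem}\label{sector}
For every measurable $p$ with values in $[0,1]$, the point $u$ stays in the sector $0\le\re u\le\im u$. In this sector $\re k_P\ge0$ for every $P$.
\end{lem}
\begin{proof}
The functions $U=u^2$ and $E=u^2+4u$ satisfy
\[
U'=U\Big(2+\frac{4p}{u+2}\Big)-8(1-p),\qquad E'=2E-4(1-p)\Big(2+u+\frac4u\Big).
\]
Initially $U<0$ and $\re E<0$. As long as $\re U\le0$, the first equation gives $(\im U)'\ge\im U\cdot\re(2+4p/(u+2))$. Hence $\im U\ge0$, that is, $\re u\ge0$. The second equation then gives $\re E<0$, so that $\re U=\re E-4\re u<0$. Thus the sector is never left.

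In the sector, both terms of \eqref{kP} have non-negative real part, since $\re(u^2(\bar u-2))=|u|^2\re u-2\re u^2\ge0$.
\end{proof}

A \emph{fork} is a solution of \eqref{chordal} on $[0,1]$ with $x_1(0)=x_2(0)=0$, whose rates are bounded away from zero and satisfy $\lambda_j=\pi_j$ almost everywhere. One example is the symmetric fork
\begin{equation}\label{sym}
f_t(w)=\tfrac12w^{2/5}(w^2-5t)^{4/5},\qquad x_{1,2}=\mp\sqrt t,\qquad \omega_{1,2}=2^{3/5}e^{\pm i\pi/5}.
\end{equation}

\begin{prop}\label{rigid}
For $1<\eta<2$ there is $\beta_-=\beta_-(\eta)>0$ such that $\beta_1,\beta_2\ge\beta_-$ on $(0,1]$ in every fork. If $\eta\le\eta_*$, then \eqref{sym} is the only fork.
\end{prop}
\begin{proof}
Here $H_2=1$ at time $0$, so letting $y\to0$ gives
\[
\log\frac1{\beta_2(t)}=J[p]:=\int_0^\infty p\,\re g(u)\,dr.
\]
By symmetry, $\log(1/\beta_1(t))=J[1-p]$. For a constant $P\in(0,1)$ put $V(u)=\int_u^\infty Pg/v_P$. This function is analytic in $\HH$, and $J[P]=\re V(0)$. Along the characteristic belonging to $p$ we have $pg+dV/dr=(p-P)k_P$, and $u\to\infty$. Therefore
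\begin{equation}\label{compare}
J[p]-J[P]=\int_0^\infty(p-P)\re k_P(u)\,dr.
\end{equation}
By Lemma \ref{sector}, $p\le P$ implies $J[p]\le J[P]$, and $p\ge P$ implies $J[p]\ge J[P]$.

Let $P=(1+M)/2<1$ be the essential supremum of $\max(\lambda_1,\lambda_2)$. Since $\lambda_1/\lambda_2=(\beta_1/\beta_2)^\eta$, the comparison gives
\begin{equation}\label{selfcons}
\log\frac{1+M}{1-M}\le\eta\,\Delta(M),\qquad\text{where}\quad\Delta(M)=J[P]-J[1-P].
\end{equation}

We next compute $\Delta$. With $\zeta=u+1$ we have
\[
\frac{Pg}{v_P}=\Psi_M(\zeta)-\frac1{\zeta+1},\qquad
\Psi_M(\zeta)=\frac{\zeta^2+2M\zeta-3}{\zeta^3-5\zeta+M(\zeta^2+3)}.
\]
As $\Psi_{-M}(-\zeta)=-\Psi_M(\zeta)$, it follows that $\Delta(M)=\re\int_1^{-1}\Psi_M\,d\zeta$, along any path in $\HH$. Substitute
\[
s=\frac{5\zeta-\zeta^3}{\zeta^2+3},\qquad \frac{ds}{d\zeta}=\frac{(1-\zeta^2)(\zeta^2+15)}{(\zeta^2+3)^2}.
\]
This gives
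\[
\Psi_M\,d\zeta=R(\zeta)\,\frac{ds}{s-M}+d\log(\zeta^2+3),\qquad R(\zeta)=\frac{9-\zeta^2}{15+\zeta^2}.
\]
A real $s$ with $|s|>1$ has one real preimage $\rho$, with $|\rho|>3$, and a pair of conjugate preimages. The one in $\HH$ runs from $1$ through $i\sqrt3$ to $-1$ as $s$ runs from $1$ through $\infty$ to $-1$, and we integrate along this path. By symmetry the logarithm contributes nothing to the real part. The values of $R$ at the three preimages are the residues of $\Psi_s$, so their sum is $1$. On our path, therefore,
\[
\re R=w(s):=\frac{1-R(\rho)}2=\frac{\rho^2+3}{\rho^2+15},
\]
which increases from $1/2$ to $1$ as $|s|$ increases. We obtain
\[
\Delta(M)=\int_1^\infty\frac{2M\,w(s)}{s^2-M^2}\,ds,\qquad\text{whereas}\qquad
\log\frac{1+M}{1-M}=\int_1^\infty\frac{2M\,ds}{s^2-M^2}.
\]
The quotient of these integrals is an average of $w$, whose weight shifts towards $s=1$ as $M$ grows. It is thus strictly decreasing in $M$, and it tends to $1/2$ as $M\to1$. By \eqref{compare}, its limit as $M\to0$ is
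\begin{equation}\label{gain}
\frac12\int_0^\infty\re k_{1/2}(u)\,dr=\re\int_1^{i\infty}\frac{(\zeta^2-1)(\zeta^2-9)}{\zeta^2(\zeta^2-5)^2}\,d\zeta=\frac1{\eta_*},
\end{equation}
where $u$ is the characteristic for $p=1/2$. For the last equality, write the integrand as
\[
\frac9{25\zeta^2}+\frac{24}{25(\zeta^2-5)}+\frac8{25}\Big(\frac{\zeta}{\zeta^2-5}\Big)'.
\]

If $\eta\le\eta_*$, then \eqref{selfcons} forces $M=0$. If $\eta<2$, it forces $P\le P_\eta$ for some $P_\eta<1$, and we may take $\beta_-=\exp(-J[P_\eta])$.
\end{proof}

\subsection{A random two-tip chain}
The next chain describes the aftermath of one misplaced particle. Let $x\ne0$ and start \eqref{chordal} with tips at $0$ and $x$. In each step one tip grows alone for time $1/4$, which adds a slit of height $1$. The first step is made by the tip at $x$. After that, tip $j$ is chosen with probability $\pi_j$. Let $S(x)$ be the probability that both tips are chosen infinitely often.

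\begin{lem}\label{chain}
Let $1<\eta<2$. There is $b_1=b_1(\eta)>0$ such that almost surely one of the following occurs: either one tip is chosen only finitely often and its strength tends to $0$, or both strengths are eventually larger than $2b_1$. Moreover, $0<S(x)\le C|x|^{2\eta}$.
\end{lem}
\begin{proof}
After $n$ steps, $d^2=x^2+n$. Since $y/|f_t'(x_j+iy)|$ increases to $1$ with $y$, strengths are at most $1$, and the strength of the growing tip does not decrease. For the other tip, $d^2\beta_j$ is constant.

Suppose that $n\ge x^2$ and that tip $2$ makes $qn$ of the steps in $(n,2n]$. We claim that
\begin{equation}\label{sqrtq}
\beta_2\ge\sqrt q/C\quad\text{after step }2n.
\end{equation}
Follow the backward characteristic from that time, and let $r_1\le1$ correspond to step $n$. In the sector, $|g|\le2$ and $(\im u)'\ge2(1-p)/\im u$. Hence $|u(r_1)|^2\ge2q/3$. At the initial time, $H_2$ equals $1$ or $(u+2)/u$, so $|H_2|\le|(u+2)/u|$ there. Finally,
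\[
\frac d{dr}\log\frac u{u+2}=p\,g+(1-p)k_1,\qquad\re k_1\ge0.
\]
Together these give $\log(1/\beta_2)\le2r_1+\log|1+2/u(r_1)|$, which is \eqref{sqrtq}.

Let $q_i$ be the fraction of the steps in $(2^i,2^{i+1}]$ made by a given tip. By \eqref{sqrtq}, for large $i$ this tip is chosen with probability at least $q_i^{\eta/2}/C$ at each step of the next block. If $q_i>0$ then $q_i\ge2^{-i}$. Chernoff's bound therefore gives $q_{i+1}\ge q_i^{\eta/2}/(2C)$, except with conditional probability at most $\exp(-2^{i(1-\eta/2)}/(4C))$. Since $\eta<2$, the Borel--Cantelli lemma shows that either $q_i=0$ eventually, or $\liminf q_i$ exceeds a positive constant. With \eqref{sqrtq}, this proves the dichotomy. It also proves $S(x)>0$, because both tips may be chosen in a late block.

If $|x|\le1$, the tip started at $x$ has strength at least $1/\sqrt2$ until the other one is chosen, and the other has strength $x^2/(x^2+n)$. Thus $S(x)\le C\sum_n(x^2/n)^\eta$.
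\end{proof}

We can now define the constant
\begin{equation}\label{Ceta}
C_\eta=\frac{2^{1-\eta}}{I_\eta}\int_\RR\frac{S(x)}{|x|^\eta}\,dx\in(0,\infty),\qquad I_\eta=\int_\RR\frac{dx}{(1+x^2)^{\eta/2}}.
\end{equation}

\subsection{Uniqueness of Laplacian trees}
A \emph{Laplacian tree} is a solution of \eqref{loewner} on $[0,T]$, without kicks, of the following kind. It starts with one tip. At each of finitely many distinct positive times, one tip is replaced by two that start from its position; at all other times the tips are distinct. The rates are bounded away from zero, and $\lambda_j=\pi_j$. Between the branching times this is the geodesic Laplacian path model of \cite{CM2}.

\begin{prop}\label{unique}
Let $1<\eta<\eta_*$. A Laplacian tree is determined by its initial tip, its branching times, and the choice of the tip that splits at each of them. When a tip with value $\omega_0$ splits, the values of its children start from $2^{3/5}e^{\pm i\pi/5}\omega_0$.
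\end{prop}
\begin{proof}
Up to the first branching time the hull is a straight slit. It suffices to show that two trees which agree up to some positive time agree slightly longer. Shift that time to $0$. We treat the case where a tip $x_0$ splits into $x_1$ and $x_2$; otherwise the same proof applies with the pair omitted. By \eqref{flat} and \eqref{koebe}, each tip present just before time $0$ satisfies
\begin{equation}\label{const}
H_j(x_j+\ee w,0)\to\omega_j\quad\text{as }\ee\to0,\text{ locally uniformly in }\HH.
\end{equation}

Rescale space about $x_0$ by $\ee$, time by $\ee^2$, and $F'$ by $\ee\omega_0$. As $\ee\to0$ the other tips disappear from the equation. Since $\omega_1$ and $\omega_2$ pass to the limit, every subsequential limit is a time-changed fork. By Proposition \ref{rigid}, $\omega_{1,2}(t)\to2^{3/5}e^{\pm i\pi/5}\omega_0$ as $t\downarrow0$. The other $\omega_j$ are continuous at $0$, by \eqref{arrive} and \eqref{const}. Thus the rate vectors of both trees tend to the same limit $\lambda^0$.

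Fix a small $t=\ee^2$. We express $\pi(t)$ as a function $\Gamma_\ee(\ell)$ of the past rates $\ell(s)=\lambda(ts)$, $0\le s\le1$. Let $z_j$ be the backward characteristic from $x_j(t)$, and put
\[
D=(x_2-x_1)^2/t,\qquad X_j=(x_j-x_j(0))/\ee,\qquad U_j=(z_j-x_j)^2/t.
\]
Then $D(0)=X_j(0)=U_j(1)=0$. For $\ee=0$ the equations are
\[
D'=4(\ell_1+\ell_2),\qquad X_2'=\frac{2\ell_1}{\sqrt D},\qquad
U_2'=4\ell_2-\frac{4\ell_1U_2}{\sqrt D(\sqrt{U_2}+\sqrt D)},
\]
their mirror images for tip $1$, and $X_j'=0$, $U_j'=4\ell_j$ for the other tips. For $\ee>0$ the terms are multiplied by analytic functions equal to $1$ at $\ee=0$, and analytic terms vanishing at $\ee=0$ are added.

Regard the integrated equations as equations for $D/s$, $X_j$ and $U_j/(1-s)$ in $L^\infty[0,1]$. At $(\ell,\ee)=(\lambda^0,0)$ the first unknown is a positive constant, the last stays in a compact subset of $\CC\setminus[0,\infty)$, and $\sqrt{U_2}+\sqrt D$ stays away from zero. The only singular factor is the integrable $s^{-1/2}$. Hence the equations are continuously differentiable near this point. Their linearization is triangular and of Volterra type, so it is invertible by Gr\"onwall's lemma. The implicit function theorem and \eqref{dH} now give
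\[
\log\frac1{\beta_j(t)}=A_j(\ell,\ee)+\log\big|H_j\big(x_j(0)+\ee Z_j(\ell,\ee),0\big)\big|,
\]
where $A_j$ and $Z_j\in\HH$ are continuously differentiable near $(\lambda^0,0)$. By \eqref{const}, the derivative of the last term with respect to $\ell$ tends to zero with $\ee$. Thus the derivative of $\Gamma_\ee$ at $\ell$ tends to that of $\Gamma_0$ at $\lambda^0$ as $(\ell,\ee)\to(\lambda^0,0)$.

Use as coordinates $M=(\ell_1-\ell_2)/(\ell_1+\ell_2)$, the sum $\ell_1+\ell_2$, and the other rates, with the supremum norm. The map $\Gamma_0$ assigns to the pair the strengths $\beta_0e^{-J[1-p]}$ and $\beta_0e^{-J[p]}$, where $p=(1+M)/2$, and it leaves the other strengths fixed. If $M\equiv0$, its value is $\lambda^0$ whatever the remaining coordinates are. A variation of $M$ changes only the $M$-coordinate of the value to first order, by symmetry. That coordinate is
\[
\tanh\big(\tfrac\eta2(J[p]-J[1-p])\big).
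\]
By \eqref{compare}, Lemma \ref{sector} and \eqref{gain}, its derivative has norm $\eta/\eta_*<1$. So for small $\ee$ the maps $\Gamma_\ee$ have a common Lipschitz constant less than $1$ near $\lambda^0$. Since $\lambda(t)=\Gamma_{\sqrt t}(\lambda(t\,\cdot))$ for both trees, their rates agree on a short interval.
\end{proof}

\section{Aggregation at the branching threshold}\label{agg}
We now return to the model \eqref{ale}. We view $(\Phi_{\lfloor t/c\rfloor},K_{\lfloor t/c\rfloor})_{t\le T}$ as an element of Skorokhod space, using locally uniform convergence for the maps and the Hausdorff metric for the clusters.

\begin{thm}\label{main}
Let $1<\eta<2$, let $c\to0$ with $\sigma$ as in \eqref{window}, and put $\Lambda=C_\eta\nu^{\eta-1}$.
\begin{enumerate}
\item The laws of $\mathrm{ALE}(0,\eta)$ are tight. Every limit is almost surely a Laplacian tree whose branching times form a Poisson process with intensity $\Lambda$. Its hull is the closed disk together with a finite binary tree of simple arcs. In particular, the tree is a single straight slit with probability $e^{-\Lambda T}$.
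\item If $\eta<\eta_*$, the laws converge. The limit is the unique Laplacian tree that starts at a uniform point of the circle and in which tip $j$ splits at rate $\Lambda\pi_j$. Its arcs are continuously differentiable, and at each fork the two new arcs deviate by $\pm\pi/5$ from the direction of the old one.
\end{enumerate}
\end{thm}

We first group the particles into branches. We then estimate the density \eqref{ale}, determine how often new branches appear, and pass to the limit.

\subsection{Shoots and windows}
We write $t=nc$, $F_n$ for $F_{nc}$, $m=1/|F_n'|$, and $a=2\sqrt c$. The next particle is attached at a real point $\theta$ with density proportional to $m(\theta+i\sigma)^\eta$. Attaching it amounts to running \eqref{loewner} for time $c$ with all growth at $\theta$. The corresponding slit map $w\mapsto z$ is given by
\[
\cos\frac{z-\theta}2=e^{c/2}\cos\frac{w-\theta}2,
\]
which at scale $a$ is asymptotically $z-\theta=\sqrt{(w-\theta)^2-a^2}$. By \eqref{window},
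\begin{equation}\label{ratio}
(\sigma/a)^{\eta-1}=\big((\nu/2)^{\eta-1}+o(1)\big)\,c.
\end{equation}

Fix $q=(\eta-1)/5$ and $\mu\in(1/(2\eta),1/2)$. We use small parameters $b,\delta,\ee$ and a large integer $L$, each chosen after the preceding ones. Until Section \ref{limit}, constants $C$ may depend on $\eta,\nu,T$ and $b$, while constants $C'$ may also depend on $\delta,\ee$ and $L$. Terms $o(1)$ refer to $c\to0$ and are uniform over the histories considered.

The first particle starts the first \emph{shoot}. The tip $x_j$ of a shoot is the point that corresponds to the end of its latest particle. Its \emph{crown} is the largest interval about $x_j$ that is mapped into that particle. Let $x_j$ be the tip nearest to the next attachment point $\theta$. If $|\theta-x_j|\le\delta a$, the particle \emph{extends} shoot $j$, with the kick $\xi=\theta-x_j$. Otherwise it opens a \emph{window} at shoot $j$, with \emph{offset} $x=(\theta-x_j)/a$.

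During a window the old tip is kept and the new particle carries an additional tip. We call these two the \emph{pair}, and write $\beta_0$ for the strength of the old tip just before the opening. Each further particle extends the nearest tip. The window closes when the pair has received $L$ particles. It is
\begin{itemize}
\item a \emph{success} if both members of the pair have been extended, and both strengths are at least $b_1\beta_0$ from the $L^q$-th of these particles on;
\item otherwise a \emph{failure} if all of these particles after the $L^q$-th extend the same member.
\end{itemize}
After a success both members continue as shoots. After a failure the idle member is discarded. Times that are not strictly inside a window are called \emph{ordinary}.

We divide each stretch between windows into \emph{rounds}: a round ends as soon as every shoot has been extended in it. Let $l(k,n)$ be one plus the number of rounds contained in $(k,n]$. If the current stretch began at $n_0$, put
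\begin{equation}\label{W}
W_n=\sum_{n_0<k\le n}\frac{|\xi_k|}{a\sqrt{l(k,n)}}+\frac{L^q}{\sqrt{L+l(n_0,n)}},
\end{equation}
where the last term is included only if the stretch follows a failure. Inside windows put $W_n=0$. This quantity will control the attraction of abandoned tips. An ordinary time is \emph{quiet} if $(n-n_0)c\ge1/|\log c|$, if $W_n\le c^\mu$, and if every shoot has received at least $c^{-1/20}$ of the last $c^{-1/10}$ particles.

A window is \emph{regular} if it lasts at most $c^{-1/10}$ steps, its kicks have total size at most $c^\mu a$, the particles of the pair lie within distance $c^{1/4}$ of the end of the old shoot, and each crown always contains the interval of radius $r'a$ about its tip. Here $r'=r'(b,\delta,\ee,L)>0$ is fixed in the proof of Lemma \ref{trans}.

We \emph{stop} as soon as one of the following is observed.
\begin{itemize}
\item[(A)] At an ordinary time there are more than $1/b$ shoots, or some $\beta_j<b\sqrt t$, or two tips are closer than $\max(a,b\sqrt{t-t^-})$. Here $t^-$ is the time at which the last successful window closed.
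\item[(B)] The kicks outside windows have total size more than $a$; or a window opens at a time that is not quiet, or within time $\ee$ of the previous window, or with $|x|>1/\ee$; or a window is irregular, or is neither a success nor a failure.
\end{itemize}
All statements in the next two subsections concern times $t\le T$ before stopping.

\subsection{Estimates for the attachment density}
We begin near a tip.

\begin{lem}\label{local}
Suppose that $\beta_j\ge b_0\sqrt t$, and that all particles since the latest particle of tip $j$ were attached at distance at least $d_0a$ from $x_j$. Then there are $r,C_1>0$, depending only on $b_0,d_0$ and $T$, such that the crown contains $[x_j-ra,x_j+ra]$ and
\[
|H_j(x_j+u,t)/\omega_j-1|\le C_1|u|/a,\qquad u\in\overline\HH,\ |u|\le ra.
\]
\end{lem}
\begin{proof}
While other tips grow, $\log\beta_j$ decreases at the rate $\sum_l4\lambda_l/Q(x_j-x_l)^2$. By \eqref{upper}, the integral of this rate since the latest particle of $j$ is bounded. Follow $x_j+u$ backwards over this period. As long as $|u|\le d_0a/2$, we have
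\[
|\dot u|\le C|u|\sum_l\frac{\lambda_l}{Q(x_j-x_l)^2},\qquad |G(u,d)-G(0,d)|\le\frac{C|u|}{|Q(d)|^3}.
\]
So $u$ grows by a bounded factor, and $\log(H_j/\omega_j)$ changes by $O(|u|/a)$. Just after the particle was attached at $\theta$, we have $H_j(\theta+u)=e^{c/2}F'(z)/Q(z-\theta)$. Here $F$ is the preceding map, and $z$ is the image of $\theta+u$ under the slit map, which lies near $\theta+ia$. Now apply \eqref{koebe}.
\end{proof}

At ordinary times the lemma applies with $b_0=b$ and $d_0=1/2$. We take $\delta<\min(r,1)/2$, so that kicks stay inside crowns.

To control the rest of the boundary we keep track of abandoned tips. Each kick $\xi$ of a tip $x_j$ leaves the \emph{scar} $[x_j-|\xi|,x_j+|\xi|]$. The crown of a discarded tip is also a scar. Scars are carried along by the boundary flow. For a set $E$ on the circle we write
\[
[m]_E=\sup_{s>0}s\,|\{x\in E:m(x)>s\}|.
\]

\begin{lem}\label{scars}
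Let $\dist(x)$ be the distance from $x$ to the nearest tip. Then
\[
m(x+i\sigma)^\eta\le C't^{\eta/2}\dist(x)^{-\eta}+\mathcal R(x),
\]
where $\mathcal R\ge0$ and
\[
\int_0^{2\pi}\mathcal R\le C+t^{\eta/2}\sigma^{1-\eta}\big(CW_n^{2\eta}+C'c^{2\eta\mu}\big).
\]
\end{lem}
\begin{proof}
We first work on the real line. By \eqref{dF}, the boundary flow has derivative at most $1$, and it multiplies $m$ by this derivative. Hence $m\le1$ at the points that belong to the original circle.

Let $X$ be the length of the arc from $x$ to the adjacent tip on one side. When that tip grows,
\begin{equation}\label{mX}
\dot X=\cot\frac X2\le\frac2X,\qquad \frac d{dt}\log m=-\frac2{Q(X)^2}\le-\frac2{X^2}.
\end{equation}
When another tip grows, both $X$ and $m$ decrease. So $mX$ is non-increasing between kicks. On a new particle, $m(x)|x-\theta|\le C\sqrt t$ by \eqref{upper}. It follows that
\begin{equation}\label{crown}
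m(x)\le C\sqrt t/|x-x_j|\quad\text{on the crown of }x_j.
\end{equation}

Consider a point of a particle that lies outside the scars. A kick $\xi$ multiplies $\dist(x)$ by at most $2$ if $x$ is in the crown of the kicked tip, and this happens at most once to each point. Otherwise the factor is at most $1+C'|\xi|/a$. Discarding a tip multiplies $\dist(x)$ by at most $C'$, and there are at most $1+T/\ee$ windows. Hence
\begin{equation}\label{off}
m(x)\le C'\sqrt t/\dist(x)\quad\text{on particles, outside the scars.}
\end{equation}

Next we show that the scars $E$ satisfy
\begin{equation}\label{scarsum}
\sum_E[m]_E^{1/2}\le t^{1/4}(CW_n+C'c^\mu).
\end{equation}
If the flow has derivative at most $\kappa$ on $E$, it multiplies $[m]_E^{1/2}$ by at most $\kappa$. A scar begins as part of a crown, so initially $[m]_E\le C\sqrt t$ by \eqref{crown}. The particle that follows a kick $\xi$ gives $\kappa\le C|\xi|/a$ and leaves the scar within distance $2a$ of the tip.

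Suppose that a scar is within distance $X_0$ of a tip, which then grows for a total time $\tau$ before another window opens. By \eqref{mX}, its distance to that tip stays below $B+2\sqrt\tau$, where $B=X_0+2a$ allows for the kicks. So
\[
\kappa\le\exp\Big(-\int_0^\tau\frac{2\,ds}{(B+2\sqrt s)^2}\Big)\le\frac{CB}{\sqrt\tau}.
\]
Each round adds at least $c$ to $\tau$, which accounts for the sum in \eqref{W}. For a discarded tip we apply the same bound from the $L^q$-th particle of the pair on, with $X_0\le L^qa$. This accounts for the last term of \eqref{W}. Each earlier stretch ended at a quiet time, and each window is regular, so each of these contributes at most $Ct^{1/4}c^\mu$. This proves \eqref{scarsum}.

The function $\sqrt m$ is subharmonic, and has finitely many boundary singularities, each of order at most $1/2$. It is therefore bounded by the Poisson integral of its boundary values. Let $P_\sigma$ be the Poisson kernel at height $\sigma$. We have $P_\sigma*|x|^{-1/2}\le C|x|^{-1/2}$, which takes care of \eqref{off}. For a scar with $[m]_E=B$, split $\sqrt m\,1_E$ at the level $m=B/\sigma$. The lower part has $L^{2\eta}$ norm at most $C\sqrt B\,\sigma^{(1-\eta)/(2\eta)}$. The upper part has $L^1$ norm at most $C\sqrt{B\sigma}$, and $\|P_\sigma\|_{2\eta}\le C\sigma^{1/(2\eta)-1}$. Hence
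\[
\|P_\sigma*(\sqrt m\,1_E)\|_{2\eta}\le C[m]_E^{1/2}\sigma^{(1-\eta)/(2\eta)}.
\]
Minkowski's inequality and \eqref{scarsum} complete the proof.
\end{proof}

\subsection{The occurrence of forks}
The probabilities in the next lemma are conditional on the past.

\begin{lem}\label{trans}
\mbox{}
\begin{enumerate}
\item At an ordinary time, a window opens with probability at most $C'c+C\sigma^{\eta-1}t^{-\eta/2}+CW_n^{2\eta}$. Given that none opens, shoot $j$ is extended with probability $\pi_j+o(1)$, and $\EE|\xi|\le C\delta^{2-\eta}ca$.
\item At a quiet time, a window opens at shoot $j$ with offset in $dx$ with probability
\[
c\,\pi_j\,I_\eta^{-1}(\nu/2)^{\eta-1}|x|^{-\eta}\,1_{\{|x|>\delta\}}\,dx,
\]
up to an error $o(c)$ in total variation.
\item For almost every offset $x$ with $\delta<|x|\le1/\ee$, such a window is regular with probability $1-o(1)$. The choices of the pair, and their strengths divided by $\beta_0$, converge in law to the first $L$ steps of the chain in Lemma \ref{chain}.
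\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{local},
\begin{equation}\label{tipweight}
\int_{-\delta a}^{\delta a}m(x_j+u+i\sigma)^\eta\,du=(1+o(1))\,I_\eta\,\beta_j^\eta\,\sigma^{1-\eta}.
\end{equation}
With an extra factor $|u|$, the integral is at most $C\beta_j^\eta(\delta a)^{2-\eta}$. Part (1) follows from these estimates, Lemma \ref{scars} and \eqref{ratio}.

We claim that at quiet times
\begin{equation}\label{needle}
H_j(x_j+aw,t)/\omega_j\to1
\end{equation}
locally uniformly for $w\in\overline\HH$ with $w^2\notin\{1,2,\ldots\}$. During the last $c^{-1/10}$ steps the other tips were at distance at least $b|\log c|^{-1/2}/2$, and the kicks had total size at most $Cc^{\mu-1/20}a=o(a)$. Fix an integer $k>|w|^2+1$ and follow $x_j+aw$ backwards through the last $k$ particles of shoot $j$. Its rescaled position relative to the tip passes, up to $o(1)$, through the non-zero points $\sqrt{w^2-1},\ldots,\sqrt{w^2-k}$, the last of which lies in $\HH$. Along the way $H_j$ changes by a factor $1+o(1)$. At that earlier time, $H_j$ is asymptotically constant on compact subsets of $x_j+a\HH$. This follows from \eqref{flat} and \eqref{koebe}, since over the remaining steps $e\to0$ and $\tau/c\to\infty$. Comparison with $w=0$ proves \eqref{needle}.

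Thus $m(x_j+ax+i\sigma)\sim\beta_j/(a|x|)$ for almost every $x$. At a quiet time, the term $\mathcal R$ in Lemma \ref{scars} carries probability $o(c)$, since $2\eta\mu>1$. The other term justifies dominated convergence. Dividing by the sum of the integrals \eqref{tipweight} and using \eqref{ratio}, we obtain (2).

For (3) we argue by induction on the particles of the pair. By \eqref{needle}, the rescaled derivative at the opening tends to $f_0'$. While the kicks are $o(a)$, the rescaled maps, tips and strengths converge to those of the chain with the same choices, and the other strengths change by factors $1+o(1)$. In $L$ steps the strengths of the chain are bounded below in terms of $\delta,\ee$ and $L$. Hence Lemma \ref{local} applies with $d_0=\delta/2$, and this fixes $r'$. By Lemma \ref{scars} and the analogue of \eqref{tipweight}, the next particle extends tip $j$ with probability $\pi_j+o(1)$, and its kick exceeds $c^{1/2}a$ with probability $o(1)$. The pair is chosen with probability bounded below, so the number of steps in the window is tight. Finally, by \eqref{needle} and Lemma \ref{local}, the particles of the pair lie within $O(a^2/\beta_0)$ of the end of the old shoot.
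\end{proof}

\begin{prop}\label{good}
One can let $b,\delta,\ee\to0$ and $L\to\infty$ slowly with $c$ so that the following holds. The process can be coupled with a Poisson process $(t_i)$ of intensity $\Lambda$, carrying independent uniform marks $U_i\in[0,1]$, in such a way that with probability tending to $1$, up to the stopping time or $T$:
\begin{itemize}
\item[(P1)] Stopping does not occur by \textup{(B)}, and the kicks outside windows have total size $o(a)$.
\item[(P2)] The successful windows open at the times $t_i+o(1)$. The $i$-th opens at the shoot whose interval contains $U_i$, when $[0,1]$ is divided into consecutive intervals of lengths $\pi_j$.
\item[(P3)] Count steps from time $0$, or from the close of a successful window, until the next success. After $n$ steps, the number of particles received by shoot $j$ differs from the sum of the values of $\pi_j$ by $o(n+L)$, uniformly in $n$. The same holds, with error $o(L)$, for the choices between the members of the pair within a successful window.
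\end{itemize}
\end{prop}
\begin{proof}
We take the limits $c\to0$, $L\to\infty$, $\ee\to0$, $\delta\to0$ in this order, with $b$ fixed. Put $A_k=|\xi_k|/a$ for the kicks outside windows. By Lemma \ref{trans}, $\EE\sum A_k\le C\delta^{2-\eta}$.

At each ordinary step, with probability at least $1/C$, either a given shoot is extended or a window opens. So each round has conditional mean length at most $C$. Since $\sum A_k\le1$, Jensen's inequality bounds the power $2\eta$ of the sum in \eqref{W} by $\sum_kA_k\,l(k,n)^{-\eta}$. As $\eta>1$, we get
\[
\EE\sum_nW_n^{2\eta}\le C\delta^{2-\eta}+C\ee^{-1}L^{2\eta q+1-\eta},\qquad
\EE\sum_nW_n\le C'c^{-1/2}.
\]
The exponent of $L$ is negative. By the second bound, the expected number of steps with $W_n>c^\mu$ is $o(1/c)$. The other two conditions for quietness also fail at $o(1/c)$ steps on average, by the bound on the number of windows and by Chernoff's bound. Moreover,
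\[
\sigma^{\eta-1}\sum_{nc\le T}(nc)^{-\eta/2}\le C\sigma^{\eta-1}/c\to0.
\]
By Lemma \ref{trans}(1), the probability that some window opens at a time that is not quiet therefore tends to zero.

By Lemma \ref{trans}(2), the probability of an offset beyond $1/\ee$, or of two windows within time $\ee$, is at most $C\ee^{\eta-1}+C\ee\delta^{2-2\eta}+o(1)$. By Lemma \ref{trans}(3) and Lemma \ref{chain}, a window with offset $x$ is in the limit a regular success with probability $S(x)$, and a regular failure otherwise. This gives (P1).

Treat each window as a single move. By \eqref{Ceta}, at a quiet time a success occurs at shoot $j$ with probability $c\pi_j\Lambda$, up to $c$ times an error that vanishes in the limit. Maximal coupling with independent trials, one step at a time, gives (P2).

For a martingale $M_n$ started at zero with bounded increments, $\sup_n|M_n|/(n+L)\to0$ in probability as $L\to\infty$. Together with Lemma \ref{trans} this gives (P3). Failed windows do not affect the count: they take at most $C'c^{-1/10}$ steps in all, and occur only when $n\ge1/(c|\log c|)$.

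A diagonal argument, which also lets $b\to0$, completes the proof.
\end{proof}

\subsection{Passage to the limit}\label{limit}
\begin{proof}[Proof of Theorem \ref{main}]
By rotation invariance, we may take the first attachment point to be the same uniform variable for all $c$. Every sequence $c\to0$ has a subsequence along which (P1)--(P3) almost surely hold eventually. We fix such an outcome and argue deterministically. Constants may now depend on the outcome, but not on $c$ or on the slowly varying parameters.

We regard a failed window as growth of a single tip, which is kicked whenever the growth passes from one member of the pair to the other. There are at most $L^q+1$ such kicks, each of size at most $L^qa$, and they are followed by at least $L/2$ particles of the same shoot. At any later time they contribute $O(L^{2q-1/2})$ to the quantity $e$ of Lemma \ref{straight}. By (P1) and the order in which the parameters were chosen, all kicks together contribute $o(1)$ to $e$ at every time outside failed windows.

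\emph{Between forks.} While there is one shoot, Lemma \ref{straight} with $h=t$ gives $\beta_1\asymp\sqrt t$ for small $t$. Suppose that at some positive time the strengths and the distances between tips are bounded below. By Lemma \ref{apart} and \eqref{harnack}, they remain so at ordinary times until the next successful window. Since $b\to0$, stopping does not occur in this period. By (P3), each shoot receives a share of every fixed time interval that is bounded below. Hence the values $\omega_j$ pass to the limit. Moreover, by \eqref{flat}, when the next successful window opens at a tip $x_0$,
\begin{equation}\label{parent}
F'(x_0+\sqrt h\,w)/(\sqrt h\,\omega_0)\to w
\end{equation}
locally uniformly in $\HH$, for any sequence $h\to0$.

\emph{Just after a fork.} Suppose that this window opens at time $t_i+o(1)$, and fix $b_2<\min(b_1,\beta_-)$. Let $t^c$ be the first ordinary time after it at which either we stop or a member of the pair has strength less than $b_2\beta_0$. We claim that $\liminf t^c>t_i$.

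Suppose instead that $t^c\to t_i$ along a subsequence. Let $h\ge cL$ be the total time for which the pair has grown by then. Rescale space by $\sqrt h$, about a point that starts at $x_0$ and is carried by the vector field of the other shoots. As the new time variable, use the growth time of the pair divided by $h$. The other tips stay at a fixed distance and act for a time $o(1)$, so they disappear in the limit. The initial offset and the kicks have total size $o(\sqrt h)$; here we use that no further window opens within time $\ee$. So the squared gap of the pair is $4sh+o(h)$ at rescaled time $s$, and the rescaled tips are asymptotically equicontinuous.

By \eqref{parent}, a further subsequence converges to a solution of \eqref{chordal} with $x_1(0)=x_2(0)=0$. Its rates are bounded below, by (P3) and the choice of $t^c$. Hence the strengths pass to the limit, and (P3) shows that the limit is a fork. By Proposition \ref{rigid}, both strengths at time $t^c$ are at least $(\beta_--o(1))\beta_0$. Thus $t^c$ must be the stopping time. But at $t^c$ the other strengths are bounded below by \eqref{harnack}, and the gap of the pair is $(2+o(1))\sqrt h$, where $h\ge cL$ and, by (P3), $h\ge(t^c-t^-)/C$. So (A) does not occur. This contradiction proves the claim.

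A short fixed time after $t_i$, therefore, all strengths and distances are again bounded below. By induction on $i$, stopping does not occur before $T$.

\emph{The limiting maps.} Apart from kicks and windows, which move them by $o(1)$, the tips have speed at most $C/\sqrt{t-t^-}$. So every subsequence has a further subsequence along which the tips converge uniformly and the rates converge weakly. The maps then converge to a solution of \eqref{loewner}. Since the strengths pass to the limit, (P3) gives $\lambda_j=\pi_j$. The limit is a Laplacian tree with branching times $t_i$.

\emph{The limiting clusters.} We have $\beta_j\ge\sqrt t/C$ at ordinary times. By \eqref{koebe} and the estimate following it, $|F_t'(x_j+iy)|\le C$ for $0<y\le1$. Hence the end of shoot $j$ lies within $Cy$ of $F_t(x_j+iy)$, and it converges uniformly to the continuous path
\[
\gamma_j(t)=\lim_{y\downarrow0}F_t(x_j+iy)
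\]
of the limiting tree. Every particle lies within $o(1)$ of the end of its shoot, by Lemma \ref{local} and the regularity of the windows. So the clusters converge in the Hausdorff metric to the union of the closed disk and these paths.

By Lemma \ref{straight}, for $s<t$ close to $t$ we have $\gamma_j(t)=F_s(z_j)$, where $z_j\in\HH$ is close to $x_j(s)$. Thus $\gamma_j(t)$ does not belong to any earlier hull, and it differs from $\gamma_l(t)$ when $l\ne j$ and $t$ is not their common birth time. The paths therefore form a binary tree of simple arcs, attached to the disk at one point. This set has connected complement, so it is the hull of the limiting map.

We have shown that, almost surely, the sequence is relatively compact and its limit points form a compact set of trees as described in (1). The law of a random compact set in a Polish space is tight. Hence the laws of the processes are tight, and every limit in law has the stated properties. This proves (1).

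Now let $\eta<\eta_*$. By induction on $i$ and Proposition \ref{unique}, the limit up to time $t_i$ is determined by the initial point, the branching times, and the marks $U_1,\ldots,U_{i-1}$. So $U_i$ is almost surely not an endpoint of the limiting intervals in (P2), and it determines which tip splits at $t_i$. Thus there is only one limit point, and its law is the one described in (2).

Finally, \eqref{arrive} and \eqref{flat} show that $\omega_j$ is continuous between branching times, and that
\[
\gamma_j(t)-\gamma_j(t-h)=(1+o(1))\,\frac{\omega_ju^2}2,\qquad u^2=-(4+o(1))\int_{t-h}^t\lambda_j.
\]
Hence $\dot\gamma_j=-2\lambda_j\omega_j$. The angles at the forks now follow from Proposition \ref{unique}.
\end{proof}

\begin{rem}
The last formula shows that the speeds $|\dot\gamma_j|$ are proportional to $\beta_j^{\eta-1}$. The limit is thus a dielectric breakdown model for thin branches, with exponent $2\eta-2$. The value $\eta=3/2$ gives the DLA exponent $1$, which lies just below $2\eta_*-2=1.093\ldots$.
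\end{rem}

\begin{rem}
The value $\eta_*$ in Proposition \ref{rigid} is sharp. For $\eta_*<\eta<2$ there is $M>0$ with equality in \eqref{selfcons}, and the constant rates $(1\pm M)/2$ give asymmetric forks. We expect that in this range each branching selects one of these two at random, but we have not proved it.
\end{rem}

\end{document}
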